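\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathcal B}
\newcommand{\AAA}{\mathcal A}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\def\sss{\subsubsection}

\begin{document}

\title[Dimension of quadratic Julia sets]{Dimension of quadratic Julia sets:\\ Cremer points and zero area}
\author{Claude}
\date{Autonomous unpublished manuscript}

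\begin{abstract}
We prove that every quadratic Cremer Julia set has dimension two. We also prove that the hyperbolic, Hausdorff and box dimensions of a quadratic Julia set of zero area coincide, with the possible exception of Diophantine Siegel maps. Both results rest on a convergence theorem for the Poincar\'e series that holds for all quadratic polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Preamble}

The starting point of this paper is the work of Kahn and Lyubich on elephant eyes \cite{KL} and its sequel by Kahn, Kapiamba and Lyubich \cite{KKL}. They carry {\it a priori} bounds to combinatorics approaching a parabolic parameter. Such bounds are wanted for MLC, and also for the dimension theory of Julia sets (see the list of consequences in \cite{K}).

We prove no new case of MLC. We take up the second goal, with no restriction on the renormalization combinatorics.

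\section{Introduction}

The {\it hyperbolic dimension} $h=h(f)$ of a rational map is the supremum of the Hausdorff dimensions of its compact invariant expanding sets. For the Julia set $J$ we have
$$
 h\le \dim_H J\le \underline{\dim}_B J\le \overline{\dim}_B J\le 2 .
$$
A basic problem is to decide when these numbers agree. For Kleinian groups it was settled by Bishop and Jones \cite{BJ,B}. For quadratic polynomials, equality is known for hyperbolic and parabolic maps \cite{DU2,DU3}, under expansion along the critical orbit (see \cite{GS}), and for Feigenbaum Julia sets of zero area \cite{AL1}. It can fail when the area is positive \cite{AL2}.

A second long-standing question is whether a Cremer Julia set must have dimension two. Shishikura's method \cite{S} gives this for a generic rotation number. Cheraghi, DeZotti and Yang \cite{CDY} proved it for non-Herman numbers of high type. Some Cremer Julia sets have positive area \cite{BC2}. On the other hand, Siegel Julia sets of bounded type have dimension less than two \cite{McM}.

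Recall that an irrational $\theta$ is {\it Liouville} if for every $m$ the inequality $|\theta-p/q|<q^{-m}$ has infinitely many solutions, and is {\it Diophantine} otherwise. By Siegel's Theorem, Cremer cycles have Liouville rotation numbers.

\begin{thmA}
If a quadratic polynomial has a neutral cycle with Liouville rotation number, then $h=2$. In particular, the Julia set of any quadratic polynomial with a Cremer cycle has Hausdorff dimension two.
\end{thmA}

\begin{thmB}
Let $f$ be a quadratic polynomial that has no Siegel disk with Diophantine rotation number. Then the box dimension of $J$ exists and is equal to $\dim_H J$. If $\area J=0$, then both are equal to $h$.
\end{thmB}

Part of the argument works in any degree. Let $P$ be the closure of the forward orbits of the critical values. Call a rational map {\it exposed} if each of its periodic Fatou components is attracting and has a boundary point outside $P$.

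\begin{thmC}
Let $f$ be an exposed rational map of degree at least two.

{\rm (i)} If $\area J=0$, then $h=\dim_HJ=\dim_BJ$.

{\rm (ii)} If $f$ has a Cremer cycle, then $\dim_HJ=2$.
\end{thmC}

The main tool is the Convergence Theorem of \S\ref{avoid sec}: for any quadratic polynomial, the Poincar\'e series in the basin of infinity converges at all exponents $s>h$. The delicate case is that of a dense critical orbit, where no disk meeting $J$ is free of critical values. We show that each individual inverse branch has few clusters of critical values, so it can be steered around them at a small cost.

The passage from the Poincar\'e series to the box dimension follows Bishop \cite{B}; see also \cite{P2,GS,AL1}. Theorem C(i) is a short consequence of these ideas and may be known to experts. That a near-parabolic cycle produces a two-dimensional array of preimages is an idea of Shishikura \cite{S}. We make it quantitative by means of Ch\'eritat's parabolic explosion \cite{BC1}. We also rely on Lyubich's growth of moduli \cite{L} and on the Mother Hedgehog of Dudko and Lyubich \cite{DL}.

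We do not treat Diophantine Siegel maps or non-exposed maps of higher degree. Nor do we decide which Cremer Julia sets have positive area.

\section{Poincar\'e series}

\subsection{Setting}

In this section $f$ is a rational map of degree at least two, and $\infty$ belongs to an attracting cycle. (``Attracting'' includes superattracting.) Let $\AAA$ be the union of the attracting cycles and $\BB$ the union of their basins. Then $\AAA\subset P$, and inside $\BB$ the set $P$ accumulates only on $\AAA$. Distances and derivatives are Euclidean, and $J_r$ is the $r$-neighborhood of $J$.

For $w\in\BB\sm P$, let
$$
 \Xi_s(w)=\sum_{n\ge0}\ \sum_{z\in f^{-n}(w)}|Df^n(z)|^{-s}.
$$
If $U$ is a component of $\BB$, then $U\sm P$ is connected. So by the Koebe Theorem, convergence of $\Xi_s(w)$ does not depend on the choice of $w\in U\sm P$.

Fix an open neighborhood $T$ of $\AAA$ with $\overline T\subset\BB$ and $f(\overline T)\subset T$, and let
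$$
 X=f^{-1}(\overline T)\sm T .
$$
This is a compact subset of $\BB\sm\AAA$. Every orbit that starts in $\BB\sm T$ passes through it.

\subsection{Counting univalent branches}

By Denker--Urba\'nski and Przytycki \cite{DU1,P1}, $J$ carries an {\it $h$-conformal measure}. This is a probability measure $\nu$ such that $\nu(f(E))=\int_E|f'|^h\,d\nu$ for every Borel set $E$ on which $f$ is injective. Any open set meeting $J$ has positive measure, since one of its iterates covers $J$.

\begin{lem}\label{counting}
Let $\Omega$ be a simply connected domain that meets $J$ and whose closure in $\hat\C$ is disjoint from $\AAA$. Let $w\in\Omega\cap\BB$. Then for any $s>h$,
$$
 \sum_\psi|\psi'(w)|^s<\infty,
$$
where $\psi$ runs over those inverse branches of the iterates of $f$ that are univalent on the whole of $\Omega$.
\end{lem}

\begin{proof}
Take a disk $B\Subset\Omega$ centered on $J$. Take a disk $D\Subset\Omega$ centered at $w$ so small that $f^n(D)\cap D=\emptyset$ for all $n\ge1$. Then the sets $\psi(D)$ are pairwise disjoint. They omit a forward invariant neighborhood of $\AAA$, so they lie in a bounded set.

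Let $r=|\psi'(w)|$. By the Koebe Theorem and conformality of $\nu$,
$$
 \psi(D)\supset D(\psi(w),r/C),\qquad \psi(B)\subset D(\psi(w),Cr),\qquad \nu(\psi(B))\ge r^h/C .
$$
In particular, $r$ is bounded. For the branches with $2^{-k-1}<r\le2^{-k}$, the first two properties show that the sets $\psi(B)$ have overlap bounded independently of $k$. By the third one, there are $O(2^{kh})$ such branches. Now sum over $k$.
\end{proof}

\subsection{Area near the Julia set}

\begin{lem}\label{area}
Assume that the Fatou set is equal to $\BB$, and that $\Xi_s<\infty$ on $\BB\sm P$ for some $s\in(0,2)$. Then $\area(J_r\sm J)=O(r^{2-s})$ as $r\to0$.
\end{lem}

\begin{proof}
Cover $X$ by finitely many disks $D=D(x,\rho)$ such that $2D\Subset\BB\sm\AAA$ and $2D\cap P\subset\{x\}$. Let $y=x+\rho/2$.

Let $W$ be a component of $f^{-n}(D)$, and let $W^+\supset W$ be the corresponding component of $f^{-n}(2D)$. The map $f^n:W^+\to2D$ is branched only over $x$. So there is a conformal map $\Theta:\mathbb D\to W^+$ with
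$$
 f^n(\Theta(\zeta))=x+2\rho\,\zeta^m .
$$
Since $x$ is not periodic, a backward orbit of $x$ meets each critical point at most once. Hence $m$ is bounded. Applying the Koebe Theorem to $\Theta$, we obtain for any $z\in W\cap f^{-n}(y)$:
$$
 \diam W\asymp|Df^n(z)|^{-1},\qquad \dist(W,J)\ge c\,\diam W .
$$
The first estimate gives $\sum_W(\diam W)^s<\infty$. By the second one, for small $r$ the set $J_r\sm J$ is covered by those $W$ with $\diam W\le r/c$. Their total area is at most $C r^{2-s}\sum_W(\diam W)^s$.
\end{proof}

\subsection{Displacement}

\begin{lem}\label{displacement}
There are $n_0$ and $C$ such that for all $z\in\BB\sm T$ and $n\ge n_0$,
$$
 \dist(z,J)\le C\,|f^n(z)-z| .
$$
\end{lem}

\begin{proof}
Let $R=\dist(z,J)$ and $z'=f^n(z)$. We may assume $|z'-z|<R/2$. Choose $k$ with $f^k(z)\in X$. Then $f^k(z')\in f^{n-1}(\overline T)$, and these sets shrink to $\AAA$ as $n\to\infty$. So for $n\ge n_0$, the spherical distance between $f^k(z)$ and $f^k(z')$ is at least some $c>0$.

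On $D(z,R)$ the map $f^k$ omits $J$. By Montel's Theorem, it is $(C/R)$-Lipschitz on $D(z,R/2)$ with respect to the spherical metric in the range, with $C$ independent of $k$ and $z$. Hence $c\le C|z'-z|/R$.
\end{proof}

\section{Cascade combinatorics}\label{cascade sec}

In this section $f(z)=z^2+c$ has two repelling fixed points, and the critical orbit is dense in $J$. Then $f$ is not renormalizable, the basin of infinity is $\C\sm J$, and $0$ is recurrent and never lands on a fixed point. We use \cite{H,L} for reference.

\sss{Puzzle}
Let $\mathfrak q\ge2$ be the number of external rays landing at the fixed point $\alpha$. Together with an equipotential, they bound the (open) puzzle pieces of depth $0$. The pieces of depth $j$ are the components of their $f^j$-preimages. Any two pieces are nested or disjoint, and every piece meets $J$.

Let $Y^j$ be the piece of depth $j$ containing $0$, and let $Y=Y^0$. The set $Y\sm J$ is a rectangle in the B\"ottcher coordinate. So it is a simply connected domain disjoint from $P$. Fix $w\in Y\sm J$.

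\begin{lem}\label{horseshoe}
There are two distinct pieces $Z_0,Z_1\subset Y$ of the same depth $t$ that are mapped by $f^t$ univalently onto $Y$.
\end{lem}

\begin{proof}
One of the pieces of depth $1$ attached to $-\alpha$, call it $Z$, lies in $Y\sm Y^1$ and is mapped univalently onto $Y$. Let $Z^k\subset Z$ be the pullback of $Y$ by the $k$-th iterate of the inverse map $Y\to Z$. Since the critical orbit returns to $Y^1$ infinitely often, $f^{\mathfrak q}(0)\notin Z^k$ for some $k$. The map $f^{\mathfrak q}:Y^{\mathfrak q}\to Y$ is a double covering branched only at $0$. The two preimages of $Z^k$ under this map are the desired pieces.
\end{proof}

\sss{Principal nest}
Let $V^0\supset V^1\supset\dots$ be the principal nest of \cite{L}. Thus $V^n=Y^{d(n)}$, where $d(n+1)-d(n)$ is the first return time of $0$ to $V^n$. This is also the first return time to $V^n$ for every point of $V^{n+1}$.

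A level $n$ is {\it central} if the first return of $0$ to $V^n$ lands in $V^{n+1}$. In this case, the return times on levels $n$ and $n+1$ are equal. Let $n_1<n_2<\dots$ be the non-central levels, and let $n_0=-1$. By Theorem III of \cite{L}, the moduli $\operatorname{mod}(V^{n_i+1}\sm V^{n_i+2})$, $i\ge1$, grow at least linearly. We only need that they are at least some $\mu_0>0$.

The $i$-th {\it cascade} is the interval of depths
$$
 I_i=[\,d(n_{i-1}+1),\ d(n_i+1)\,),\qquad i\ge1 .
$$

\sss{Branches and hits}
A {\it branch} is an inverse branch $\phi$ of some $f^n$ defined on $Y\sm J$. Branches are univalent, and they correspond bijectively to the terms of $\Xi_s(w)$.

Let $z=\phi(w)$. For $0\le j\le n$, let $Y_j$ be the piece of depth $j$ containing $f^{n-j}(z)$. Then $Y_0=Y$ and $\phi(Y\sm J)\subset Y_n$. Call $j\ge1$ a {\it hit} if $Y_j=Y^j$. The critical values of $f^n:Y_n\to Y$ are the points $f^j(0)$, where $j$ is a hit. We call them the {\it critical values of $\phi$}.

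Let $\kappa(\phi)$ be the largest $i$ for which $I_i$ contains a hit, and let $\kappa(\phi)=0$ if there is no such $i$.

The next lemma is a puzzle version of the Fine--Wilf periodicity phenomenon for words.

\begin{lem}\label{clusters}
For any $m\ge1$, at most $d(0)+m\,\kappa(\phi)$ pieces of depth $m$ contain critical values of $\phi$.
\end{lem}

\begin{proof}
There are at most $d(0)$ hits below $d(0)$. So it is enough to show that the hits in one cascade $I_i$ account for at most $m$ pieces.

Let $a=n_{i-1}+1$, $b=n_i$ and $D=d(b+1)$. The levels $a,\dots,b$ have a common return time $p$, and $D=d(a)+(b-a+1)p$. Since $f^p$ maps $V^{l+1}$ onto $V^l$ for $a\le l\le b$, we have
$$
 f^{kp}(0)\in V^{b+1-k}\subset V^{a+1}\qquad\text{for }0\le k\le b-a .
$$
Hence, up to time $(b-a+1)p$, the critical point returns to $V^a$ only at multiples of $p$.

Let $j<j'$ be hits in $I_i$. Then $f^{j'-j}(0)\in Y^j\subset V^a$ and $j'-j<(b-a+1)p$. So $j'\equiv j$ modulo $p$.

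The points $0$ and $f^p(0)$ lie in the piece $V^b$ of depth $D-p$. Therefore $f^j(0)$ and $f^{j+p}(0)$ lie in the same piece of depth $m$ whenever $j+p\le D-m$. Thus all hits $j\le D-m$ in $I_i$ account for one piece. At most $m-1$ other hits remain.
\end{proof}

\begin{lem}\label{size}
We have $|\phi'(w)|\le Ce^{-\mu_0\kappa(\phi)}$, with $C$ independent of $\phi$.
\end{lem}

\begin{proof}
Let $\kappa=\kappa(\phi)$. The values of all branches lie in a bounded set, so we may assume $\kappa\ge3$. The orbit of $z$ visits $V^{n_{\kappa-1}+1}$. Hence for each $1\le i\le\kappa-2$ there is a first moment $t_i$ at which it visits $V^{n_i+2}$, and $t_1\le t_2\le\cdots$.

The pullback of $V^{n_i+1}$ along $z,\dots,f^{t_i}(z)$ is univalent. Indeed, suppose the piece of this pullback at some moment before $t_i$ contains $0$. It is mapped onto $V^{n_i+1}$ by a positive iterate, so it is contained in $V^{n_i+2}$. This contradicts the choice of $t_i$.

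Thus $z$ is surrounded by an annulus of modulus at least $\mu_0$, bounded by the pieces of depths $t_i+d(n_i+1)$ and $t_i+d(n_i+2)$. Since
$$
 t_i+d(n_i+2)\le t_{i+1}+d(n_{i+1}+1),
$$
these annuli are disjoint and nested. By the Gr\"otzsch inequality, the innermost piece has diameter $O(e^{-\mu_0\kappa})$. It meets $J$, so $\dist(z,J)=O(e^{-\mu_0\kappa})$. Finally, $|\phi'(w)|\le C\dist(z,J)$ by the Koebe $1/4$-Theorem.
\end{proof}

\section{Avoidance Argument}\label{avoid sec}

\subsection{Sparse postcritical set}

\begin{prop}\label{sparse}
Let $f$ be a rational map as in \S3, and let $U$ be a component of $\BB$ with $\partial U\not\subset P$. Then $\Xi_s<\infty$ on $U\sm P$ for all $s>h$.
\end{prop}

\begin{proof}
Take a disk $\Omega$ centered on $\partial U$ whose closure is disjoint from $P$, and a point $w\in\Omega\cap U$. All inverse branches are univalent on $\Omega$, so Lemma \ref{counting} applies.
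\end{proof}

\subsection{Dense postcritical set}

\begin{prop}\label{dense}
Under the assumptions of \S\ref{cascade sec}, $\Xi_s(w)<\infty$ for all $s>h$.
\end{prop}

\begin{proof}
Let $g_i:Y\to Z_i$ be the inverse maps from Lemma \ref{horseshoe}. They map $Y\sm J$ into itself. For a binary word $\om$ of length $\ell$, let $g_\om$ be the corresponding composition. The sets $g_\om(Y)$ are $2^\ell$ distinct pieces of depth $t\ell$.

Given a branch $\phi$, let $\ell=\ell(\phi)\ge1$ be the smallest integer with
$$
 2^\ell>d(0)+t\ell\,\kappa(\phi).
$$
By Lemma \ref{clusters}, there is a word $\om$ of length $\ell$ such that $g_\om(Y)$ contains no critical value of $\phi$. Then $\psi_\phi=\phi\circ g_\om$ extends to a univalent inverse branch on the whole of $Y$.

By the Koebe Theorem, there is $c\in(0,1)$ such that
$$
 |(\eta\circ g_i)'(w)|\ge c\,|\eta'(w)|,\qquad i=0,1,
$$
for every univalent $\eta:Y\sm J\to\C$. Applying this $\ell$ times, we obtain
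\begin{equation}\label{cost}
 |\psi_\phi'(w)|\ge c^{\ell}\,|\phi'(w)| .
\end{equation}

For fixed $\ell$, the correspondence $\phi\mapsto\psi_\phi$ is injective. Indeed, $\psi_\phi$ determines the order $n$ of $\phi$. It then determines $g_\om=f^n\circ\psi_\phi$, and hence $\phi$ on an open set.

If $\ell\ge2$, minimality of $\ell$ gives $\kappa(\phi)\ge(2^{\ell-1}-d(0))/t\ell$. So by Lemma \ref{size},
$$
 |\phi'(w)|\le C\exp(-\gamma\,2^\ell/\ell)
$$
for some $\gamma>0$ and all $\ell\ge1$.

Choose $s'\in(h,s)$ and write $|\phi'|^s=|\phi'|^{s-s'}|\phi'|^{s'}$. Together with (\ref{cost}), this yields
$$
 \Xi_s(w)\le C\sum_{\ell\ge1}c^{-\ell s'}\exp\bigl(-(s-s')\gamma\,2^\ell/\ell\bigr)\cdot\sum_\psi|\psi'(w)|^{s'},
$$
where $\psi$ runs over the inverse branches univalent on $Y$. The first sum converges. The second one converges by Lemma \ref{counting}.
\end{proof}

\subsection{Convergence Theorem}

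\begin{thm}\label{convergence}
For any quadratic polynomial and any $s>h$, the series $\Xi_s$ converges at every point of the basin of infinity outside $P$.
\end{thm}

\begin{proof}
The boundary of the basin is $J$. If $J\not\subset P$, apply Proposition \ref{sparse}.

Assume $J\subset P$. Then the critical orbit lies in $J$ and is dense in it, so there are no finite attracting or parabolic cycles. There is no irrationally neutral fixed point either. For in that case, by \cite{DL}, the critical point belongs to a compact set $H$ (the Mother Hedgehog) such that $f:H\to H$ is a homeomorphism. We would have $J\subset H$, while $f$ is not injective on $J$.

So both fixed points are repelling, and Proposition \ref{dense} applies.
\end{proof}

\section{Near-parabolic cycles}

\subsection{Setting}

Let $f(z)=e^{2\pi i\theta}z+z^2$, where $\theta$ is Liouville. Choose a sequence of reduced fractions $p/q\to\theta$ such that
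$$
 t=\theta-p/q,\qquad \eps=|t|,\qquad \frac{\log(1/\eps)}{\log q}\to\infty .
$$
All statements below hold far enough in this sequence, with constants depending only on $\theta$. Note that both $q$ and $\eps^{1/q}$ are of the form $\eps^{o(1)}$.

For complex $\tau$, let $\la=e^{2\pi i(p/q+\tau)}$ and $f_\tau(z)=\la z+z^2$, so that $f=f_t$. Let $G_\tau$ be the Green function of $f_\tau$.

We will use the following facts from \cite{BC1}. For $0<|\tau|<q^{-3}$, the map $f_\tau^q$ has no multiple fixed points. Moreover, there is a holomorphic function $\chi$ on the disk $\{|\de|<q^{-3/q}\}$, with $\chi(0)=0$, such that for $\de\ne0$ the points $\chi(\zeta\de)$, $\zeta^q=1$, form a cycle of period $q$ for $f_{\de^q}$.

Periodic points of these maps have modulus at most $3$, so $|\chi|\le3$. The multiplier $\mu(\tau)$ of the cycle is holomorphic for $|\tau|<q^{-3}$, and $|\mu|\le8^q$.

\subsection{Multiplier and speed}

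\begin{lem}\label{multiplier}
{\rm (i)} We have $\mu(t)-1=-2\pi iq^2t+O(q^6\eps^2)$.

{\rm (ii)} There is $\de_0$ with $\de_0^q=t$ and $|\chi'(\de_0)|\ge1/2q$.
\end{lem}

\begin{proof}
Write $f_0^q(z)=z+Az^{q+1}+\cdots$. For fixed $q$,
$$
 f_\tau^q(z)-z=z\,\bigl(2\pi iq\tau+Az^q+O(\tau^2)+O(\tau z)+O(z^{q+1})\bigr).
$$
Substituting $z=\chi(\de)$ and $\tau=\de^q$, we find
\begin{equation}\label{jets}
 A\,\chi'(0)^q=-2\pi iq,\qquad \mu(0)=1,\qquad \mu'(0)=-2\pi iq^2 .
\end{equation}

(i) The function $u(\tau)=(\mu(\tau)-1)/(\mu'(0)\tau)$ has no zeros in $\{|\tau|<q^{-3}\}$, and $u(0)=1$. By the Maximum Principle, $|u|\le e^{Cq}$. The Borel--Carath\'eodory inequality for $\log u$ gives $\log u(t)=O(q^4\eps)$, and the assertion follows.

(ii) Let $\la=e^{2\pi ip/q}$. Define a polynomial $k(z)=k_1z+\dots+k_qz^q$ by
$$
 k_1=1,\qquad (\la^n-\la)\,k_n=\sum_{i+j=n}k_ik_j\quad(2\le n\le q).
$$
Then $k^{-1}\circ f_0\circ k(z)=\la z+bz^{q+1}+\cdots$, where $b=\sum_{i+j=q+1}k_ik_j$. Hence $|A|=q|b|$.

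All the divisors satisfy $|\la^n-\la|\ge4/q$. By induction, $|k_n|\le \mathrm{Cat}_{n-1}\,(q/4)^{n-1}$, where $\mathrm{Cat}_n\le4^n$ are the Catalan numbers. So $|b|\le4q^{q-1}$, and (\ref{jets}) gives $|\chi'(0)|\ge1/q$.

Write $\chi=\sum\chi_n\de^n$. The average of $\chi'$ over the $q$-th roots of $t$ is
$$
 \sum_{j\ge0}(jq+1)\,\chi_{jq+1}\,t^j=\chi'(0)+O(q^4\eps),
$$
by the Cauchy estimates. So one of these roots has the desired property.
\end{proof}

\subsection{Critical orbit}

\begin{lem}\label{bounded orbit}
For $|\tau|\le1/6q^3$, we have $G_\tau(-\la/2)<C_1\,2^{-q}$.
\end{lem}

\begin{proof}
Let $c(\tau)=f_\tau^{q-1}(-\la/2)$. We claim that for $|\tau|<1/3q^3$, this point differs from both fixed points $0$ and $1-\la$.

Otherwise $f_\tau$ is postcritically finite with both fixed points repelling. Since $\la$ is close to $e^{2\pi i\theta}\neq1$, we have $\Re\la<1$, so $0$ is the $\alpha$-fixed point. Let $p'/q'$ be its combinatorial rotation number. The first $q'-1$ images of the critical point lie in the non-critical sectors at $\alpha$, which contain no fixed points. Hence $q'\le q-1$.

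By the Yoccoz inequality \cite{H}, modulo $1$ the number $p/q+\tau$ lies in a disk of radius $\log2/(2\pi q')<1/q'$ tangent to $\mathbb R$ at $p'/q'$. Since $|p/q-p'/q'|\ge1/qq'$, the distance from $p/q$ to this disk is at least
$$
 \frac1{q'}\Bigl(\sqrt{1+q^{-2}}-1\Bigr)\ge\frac1{3q^3}.
$$
This proves the claim.

So $c(\tau)/(1-\la)$ omits $0$ and $1$, and it is bounded at $\tau=0$. By Schottky's Theorem, $c(\tau)$ is bounded for $|\tau|\le1/6q^3$. It remains to note that $G_\tau(-\la/2)=2^{1-q}\,G_\tau(c(\tau))$.
\end{proof}

\subsection{Almost identical return}

For $|x|<1$, let $\si(x)=\chi(\de_0e^{x/q})$. This is a fixed point of $f^q_{\tau(x)}$, where $\tau(x)=te^x$. Let
$$
 \si_0=\si(0),\qquad \varrho=|\si'(0)|,\qquad v(z)=f^q(z)-z .
$$
By Lemma \ref{multiplier}(ii) and the Cauchy estimate, $\eps^{1/q}/2q^2\le\varrho\le3$. Thus $\varrho=\eps^{o(1)}$.

\begin{lem}\label{almost id}
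There are $R=c\varrho^2$ and $M=Cq^3/\varrho^2$ such that $|v|\le M\eps$ and $G_t<1$ on the disk $D(\si_0,R)$.
\end{lem}

\begin{proof}
Let $E_\tau=\{G_\tau<C_12^{-q}\}$. On this set $|f_\tau^q|\le C$. By Lemma \ref{bounded orbit}, $\partial E_\tau$ is a Jordan curve that moves holomorphically, by means of the B\"ottcher coordinate, for $|\tau|<1/6q^3$. The trajectories $y(\tau)$ of this motion are bounded. So $|y'(\tau)|\le Cq^3$ for $|\tau|\le1/12q^3$.

For any trajectory, the function $u(x)=\si(x)-y(\tau(x))$ is bounded in the unit disk. It has no zeros, since $\si(x)$ is periodic while $y(\tau(x))$ escapes. Moreover,
$$
 |u'(0)|\ge\varrho-Cq^3\eps\ge\varrho/2 .
$$
The gradient estimate for the positive harmonic function $\log(C/|u|)$ gives
$$
 |u'(0)|\le2|u(0)|\log\frac C{|u(0)|}\le C'|u(0)|^{1/2}.
$$
Hence $\dist(\si_0,\partial E_t)\ge c\varrho^2$.

By the bound on the speed of the motion, after decreasing $c$ we have
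$$
 D(\si_0,c\varrho^2)\subset E_\tau\qquad\text{for }|\tau-t|\le c'\varrho^2/q^3 .
$$
For $z$ in this disk, the Cauchy estimate in $\tau$ yields
$$
 |f^q_{\tau(x)}(z)-f^q_t(z)|\le Cq^3\eps/\varrho^2\qquad\text{for all }|x|<1 .
$$
Finally, $|\si|\le3$ and $|\si'(0)|=\varrho$. So by Landau's Theorem, decreasing $c$ once more, every $z\in D(\si_0,c\varrho^2)$ is equal to some $\si(x)$. For this $x$ we have $f^q_{\tau(x)}(z)=z$, and the conclusion follows.
\end{proof}

\subsection{Divergence}

\begin{prop}\label{divergence}
For any $s<2$, the series $\Xi_s$ of $f$ diverges in the basin of infinity.
\end{prop}

\begin{proof}
We may assume $s>0$. Write $\mu=\mu(t)$ and $G=G_t$.

\smallskip\noindent{\it Step 1: the drift away from $\si_0$ is slow.}
Write
$$
 v(z)=(\mu-1)(z-\si_0)\,b(z),\qquad b(\si_0)=1 .
$$
Since $|\mu-1|\asymp q^2\eps$, Lemma \ref{almost id} and the Maximum Principle give $|b|\le M/R$ on $D(\si_0,R)$. Let $R_1=R^2/20M=\eps^{o(1)}$. By the Schwarz Lemma,
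$$
 |b(z)-1|\le\frac{|z-\si_0|}{10R_1}\qquad\text{on }D(\si_0,R_1).
$$
In particular, $|v'|\le C|\mu-1|$ on $D(\si_0,R_1/2)$.

On the punctured disk of radius $R_1$, consider the harmonic function
$$
 L(z)=\log|z-\si_0|+\Re\int_{\si_0}^z\Bigl(\frac1{b(\zeta)}-1\Bigr)\frac{d\zeta}{\zeta-\si_0}.
$$
The second term is at most $1/9$ in absolute value, and $dL=\Re\bigl((\mu-1)\,dz/v\bigr)$.

Let $0<|z-\si_0|\le R_1/4$. On the segment from $z$ to $f^q(z)=z+v(z)$ we have $v=v(z)(1+O(|\mu-1|))$. Integrating and using Lemma \ref{multiplier}(i), we obtain
\begin{equation}\label{drift}
 L(f^q(z))-L(z)=\Re(\mu-1)+O(|\mu-1|^2)=O(q^6\eps^2).
\end{equation}

\smallskip\noindent{\it Step 2: a ray makes many steps near $\si_0$.}
The point $\si_0$ is repelling, since a quadratic polynomial has at most one finite non-repelling cycle. As $J$ is connected, some periodic ray lands at $\si_0$ \cite{M1}.

This ray is unique. Indeed, a repelling cycle with two rays landing at one point exists only for parameters in a wake of the Mandelbrot set \cite{M2}. Wakes are open and disjoint from the main hyperbolic component, while $f$ lies on the boundary of that component. Hence the ray is invariant under $f^q$.

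Take a point on the ray close to $\si_0$. Its $f^q$-orbit escapes, so it crosses the annulus
$$
 \{R_1/10\le|z-\si_0|\le R_1/4\}.
$$
Across this annulus $L$ changes by more than $1/2$. By (\ref{drift}), the orbit has at least $c/(q^6\eps^2)$ points $z_k$ in the annulus. At each of them, $|v(z_k)|\ge c\,q^2\eps R_1$.

\smallskip\noindent{\it Step 3: each step contributes to the series.}
The arc of the ray from $z_k$ to $f^q(z_k)$ has length
$$
 \int\frac{G}{|\nabla G|}\,d\log G\ \ge\ |v(z_k)|,
$$
where $\log G$ ranges over an interval of length $q\log2$. So this arc contains a point $y_k$ at which $G/|\nabla G|\ge c\,q\eps R_1$.

We have $G(y_k)<1$. Choose $n(k)$ with $1\le2^{n(k)}G(y_k)<2$. Since $G\circ f^n=2^nG$,
$$
 |Df^{n(k)}(y_k)|^{-1}\asymp\frac{G(y_k)}{|\nabla G(y_k)|}\ge c\,q\eps R_1 .
$$
The arcs are consecutive, so each value of $n(k)$ occurs at most twice.

Fix $w$ with $G(w)=1$. Continue the corresponding inverse branch from $f^{n(k)}(y_k)$ to $w$ along a path of bounded length in $\{1\le G\le2\}$. By the Koebe Theorem, this gives a term of $\Xi_s(w)$ of comparable size and of the same order $n(k)$. Therefore
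$$
 \Xi_s(w)\ge\frac{c}{q^6\eps^2}\,(q\eps R_1)^s=\eps^{\,s-2+o(1)} .
$$
The left-hand side does not depend on $p/q$, while the right-hand side tends to infinity.
\end{proof}

\section{Dimension}

\sss{Proof of Theorem A}
For a neutral fixed point, Theorem \ref{convergence} and Proposition \ref{divergence} give $h=2$.

Let the cycle have period $k>1$. Then $f^k$ has a quadratic-like restriction that is hybrid equivalent to a polynomial with a fixed point of the same multiplier \cite{DH,N}. The conjugacy takes expanding sets to expanding sets, since expansion amounts to uniform shrinking of univalent pullbacks of small disks. Being quasiconformal, it takes sets of dimension tending to $2$ to sets of dimension tending to $2$ \cite{A}. So $h(f)=2$. \qed

\sss{Proof of Theorem C}
If $J=\hat\C$, there is nothing to prove. Otherwise, normalize $f$ as in \S3. The Fatou set is equal to $\BB$. Every Fatou component has a boundary point outside $P$, since some iterate maps its boundary onto the boundary of a periodic component, and $f(P)\subset P$. By Proposition \ref{sparse} and Lemma \ref{area},
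\begin{equation}\label{outer area}
 \area(J_r\sm J)=O(r^{2-s})\qquad\text{for all }s\in(h,2).
\end{equation}

(i) If $h=2$, all the dimensions are equal to $2$. If $h<2$ and $\area J=0$, then (\ref{outer area}) shows that $O(r^{-s})$ squares of an $r$-grid meet $J$. Hence $\overline{\dim}_BJ\le h$.

(ii) Let $a$ be a Cremer point of period $k$ and multiplier $\la$. We may assume $h<2$. Fix $s\in(h,2)$ and an integer $m\ge2$ with $m(2-s)>2$. By Siegel's Theorem, there are infinitely many $q$ with $|\la^q-1|\le q^{-m}$.

In a suitable local coordinate $\xi$ with $\xi(a)=0$ and $\xi'(a)=1$, the map $f^k$ has the form $F(\xi)=\la\xi+O(\xi^{m+1})$. For $|\xi|\le1/q$ and $q$ large, induction gives
$$
 |F^j(\xi)-\la^j\xi|\le Cj\,q^{-m-1},\qquad j\le q .
$$
Hence $|f^{kq}(z)-z|\le Cq^{-m}$ on the disk $D_q=D(a,1/2q)$. By Lemma \ref{displacement}, $D_q\subset J_r$ with $r=Cq^{-m}$. By (\ref{outer area}),
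$$
 \area(D_q\sm J)=O(q^{-m(2-s)})=o(\area D_q).
$$
So $J$ has positive area, and $\dim_HJ=2$. \qed

\sss{Proof of Theorem B}
If $\area J>0$, the Hausdorff and box dimensions are equal to $2$. So let $\area J=0$.

Hyperbolic maps are exposed, so they are covered by Theorem C. For parabolic maps, the three dimensions coincide by \cite{DU2,DU3}. Maps with a Liouville Siegel disk are covered by Theorem A.

In all remaining cases the Fatou set is the basin of infinity. Then Theorem \ref{convergence} and Lemma \ref{area} give (\ref{outer area}), and we conclude as in Theorem C(i). \qed

\medskip
In particular, the dichotomy found for Feigenbaum maps in \cite{AL1} holds for all combinatorics: for the elephant eyes of \cite{KL}, and equally for maps without {\it a priori} bounds.

\begin{cor}
For any infinitely renormalizable quadratic polynomial, either $\area J>0$ or $h=\dim_HJ=\dim_BJ$.
\end{cor}

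\end{document}
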